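\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exm}[thm]{Example}
\newtheorem{clm}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}

\def\eps{\varepsilon}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\st}{start}
\DeclareMathOperator{\en}{end}
\numberwithin{equation}{section}

\title{A Dirac type condition for directed and\\ properly coloured paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $D$ be an oriented graph with minimum out-degree at least~$d$. We prove that if $d$ is large, then $D$ has a directed path of length~$2d$. This is best possible, and it settles a conjecture of Thomass\'e for large~$d$. The previous bound was $3d/2$. Moreover, if $D$ has girth at least $g$ and $d$ is large in terms of~$g$, then there is a directed path of length at least $gd/50$, which is optimal up to the constant. Both results yield long properly coloured paths in edge-coloured graphs.
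\end{abstract}

\section{Introduction}

Graphs and digraphs are finite and have no loops or parallel edges. An \emph{oriented graph} is a digraph with no cycle of length two. Paths and cycles in digraphs are always directed, and their \emph{length} is their number of arcs. The \emph{girth} of a digraph $D$ is the length of a shortest cycle, and $\delta^+(D)$ is the minimum out-degree.

A subgraph of an edge-coloured graph $G$ is \emph{properly coloured}, or \emph{p.c.}, if adjacent edges receive different colours. The \emph{minimum colour degree} $\delta^c(G)$ is the largest $d$ such that every vertex meets at least $d$ colours. We are interested in the length of the paths that are forced by $\delta^c$ and by $\delta^+$. Both subjects are surveyed in~\cite{BG}.

Lo~\cite{Lo1} proved the following Dirac type theorem.

\begin{thm}[Lo~\cite{Lo1}] \label{thm:Lo}
If $\delta^c(G)\ge d\ge2$, then $G$ has a p.c.\ path of length $2d$ or a p.c.\ cycle of length at least $d+1$.
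\end{thm}

He also showed that p.c.\ paths become much longer when long p.c.\ cycles are forbidden. Two questions arise. When is there a path of length about $2d$ even in the presence of a long cycle? What happens if we forbid short cycles instead of long ones?

Oriented graphs are the basic test case for such questions. If every arc is coloured by its head, then the p.c.\ cycles are precisely the directed cycles, and the colour degree of a vertex is its out-degree or one more, see~\cite{Lo2}. Conversely, several colour degree problems reduce to oriented graphs~\cite{DHWY}. For directed paths, both questions are addressed by a conjecture of Thomass\'e (see~\cite{BG,Sullivan}), which says that minimum out-degree $d$ and girth $g$ force a path of length $(g-1)d$. This would imply the Caccetta--H\"aggkvist conjecture. It was disproved for even $g\ge4$ by Bai and Manoussakis~\cite{BM}, and for all $g\ge4$ by Cheng and Keevash~\cite{CK}. What remains is the case $g=3$.

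\begin{conj}[Thomass\'e] \label{conj:T}
Every oriented graph $D$ has a path of length $2\delta^+(D)$.
\end{conj}

Jackson~\cite{Jackson} found a path of length $2d$ when all in-degrees, as well as all out-degrees, are at least~$d$. Without the in-degree condition, the best bound we know of is the following.

\begin{thm}[Cheng and Keevash~\cite{CK}] \label{thm:CK}
Every oriented graph $D$ has a path of length at least $\lfloor 3\delta^+(D)/2\rfloor$.
\end{thm}

Our main result is that Conjecture~\ref{conj:T} holds exactly once the degree is large. The method says nothing about small degrees.

\begin{thm} \label{thm:main}
There exists $d_0$ such that, for every integer $d\ge d_0$, every oriented graph $D$ with $\delta^+(D)\ge d$ has a path of length~$2d$.
\end{thm}

There is no restriction on the order of~$D$. A regular tournament on $2d+1$ vertices shows that the theorem is best possible.

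For larger girth, the following example from~\cite{CK} limits what can be true.

\begin{exm} \label{exm:lift}
Let $r\ge2$. Take vertices $x_0,\dots,x_d$ and disjoint $d$-sets $Y_{i,j}$ of new vertices, for $0\le i\le d$ and $1\le j<r$. Add all arcs from $x_i$ to $Y_{i,1}$, from $Y_{i,j}$ to $Y_{i,j+1}$, and from $Y_{i,r-1}$ to $\{x_{i'}:i'\ne i\}$. Every out-degree is $d$ and the girth is~$2r$. Deleting the $x_i$ splits a path into at most $d+2$ pieces with at most $r-1$ vertices each. So every path has fewer than $r(d+2)$ vertices.
\end{exm}

Cheng and Keevash~\cite{CK} conjectured that there is always a path of length $cgd$, for an absolute constant $c>0$. Their lower bound for general digraphs stays below $2d$ however large the girth is. We prove this conjecture when $d$ is large in terms of~$g$.

\begin{thm} \label{thm:girth}
For every $g$ there exists $d_0$ such that every digraph $D$ with girth at least $g$ and $\delta^+(D)\ge d\ge d_0$ has a path of length at least $gd/50$.
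\end{thm}

We now return to edge-coloured graphs. Call an edge-colouring \emph{degenerate} if the vertices can be coloured so that each edge has the colour of one of its endpoints. For these colourings, the cycle in Theorem~\ref{thm:Lo} can be dispensed with at the cost of two edges.

\begin{cor} \label{cor:deg}
If $G$ has a degenerate edge-colouring and $\delta^c(G)$ is sufficiently large, then $G$ has a p.c.\ path of length $2\delta^c(G)-2$.
\end{cor}

For arbitrary colourings we answer the second question, provided that the colour degree is at least logarithmic.

\begin{cor} \label{cor:girth}
For every $g$ there exists $d_0$ such that the following holds. If $G$ is an edge-coloured graph on $n$ vertices with $\delta^c(G)\ge d>\max\{d_0,32\ln n\}$, then $G$ has a p.c.\ path of length at least $gd/400$ or a p.c.\ cycle of length less than~$g$.
\end{cor}

Section~\ref{sec:prelim} contains notation and two lemmas on disjoint paths. Theorems~\ref{thm:main} and~\ref{thm:girth} are proved in Sections~\ref{sec:main} and~\ref{sec:girth}. The corollaries and their sharpness are treated in Section~\ref{sec:col}.

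\section{Preliminaries} \label{sec:prelim}

Let $D$ be a digraph and let $X,Y\subseteq V(D)$. We write $d^+(v,X)$ for the number of out-neighbours of $v$ in~$X$, and $e(X,Y)$ for the number of arcs from $X$ to~$Y$. The number of vertices of a path or cycle $P$ is~$|P|$. When a cycle $C$ is fixed, $v^+$ is the successor of $v$ on~$C$, and $X^+=\{v^+:v\in X\}$. We put $[j]=\{1,\dots,j\}$, and $a\ll b$ means that $a$ is sufficiently small in terms of~$b$.

A \emph{path system} $\cP$ is a set of vertex-disjoint paths, where single vertices are allowed. We write $V(\cP)$ for its vertex set, and $v(\cP)=|V(\cP)|$. The first and last vertices of its paths are its \emph{starts} and \emph{ends}. They form the sets $\st(\cP)$ and $\en(\cP)$.

A set $X\subseteq V(D)$ is a \emph{$k$-trap} if every non-empty $Y\subseteq V(D)\setminus X$ contains a vertex with at least $k$ out-neighbours outside~$Y$. A superset of a $k$-trap is a $k$-trap. The first lemma says that many disjoint paths can be led back to a trap, with their ends in a small set that is fixed in advance.

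\begin{lma} \label{lma:link}
Let $k\ge2$, let $X$ be a $k$-trap of $D$ and let $V_0\subseteq V(D)\setminus X$. Then there is a set $Z\subseteq V(D)\setminus X$ with $|Z|\le k|V_0|$ such that
\begin{enumerate}
\item[\rm (i)] $d^+(z,X)\ge k/2$ for all $z\in Z$;
\item[\rm (ii)] if $A\subseteq V_0$ and $U\subseteq V(D)\setminus A$ satisfy $|A|+|U|\le k/2$, then $D-X-U$ has a path system $\cP$ with $\st(\cP)=A$ and $\en(\cP)\subseteq Z$.
\end{enumerate}
\end{lma}

\begin{proof}
Call $z\notin X$ \emph{rich} if $d^+(z,X)\ge k/2$, and let $m=\lfloor k/2\rfloor$. Suppose that $v\in V_0$ is not rich. We claim that $D-X$ has a fan of $m$ paths from $v$ to rich vertices, disjoint apart from~$v$. If not, then by Menger's theorem some set $U'\not\ni v$ of fewer than $m$ vertices meets every path in $D-X$ from $v$ to a rich vertex. Let $Y$ be the set of vertices reachable from $v$ in $D-X-U'$. Some vertex of $Y$ has at least $k$ out-neighbours in $X\cup U'$. This vertex is rich, a contradiction.

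Let $Z$ consist of the rich vertices of $V_0$ and the ends of these fans. If (ii) fails, then some set $U'$ with $|U'|<|A|$ meets all paths from $A$ to $Z$ in $D-X-U$. Pick $v\in A\setminus U'$. Since $|U\cup U'|<m$, either $v\in Z$ or a path of its fan avoids $U\cup U'$. This is again a contradiction.
\end{proof}

We say that a path system $\cP'$ \emph{extends} $\cP$ if
\[
V(\cP)\subseteq V(\cP'),\qquad \st(\cP)\subseteq\st(\cP'),\qquad |\en(\cP)\setminus\en(\cP')|\le v(\cP')-v(\cP).
\]
This relation is transitive. The next lemma is the source of the exact value~$2d$. Its proof resembles the use of waves in Menger-type theorems, see~\cite{AB}.

\begin{lma} \label{lma:wave}
Let $D$ be an oriented graph with $\delta^+(D)\ge d$. Let $\cP$ be a path system with $v(\cP)\le2d$ whose paths have at most two vertices each. Then $\cP$ has an extension $\cP'$ with the same starts such that either $v(\cP')=2d$, or $v(\cP')<2d$ and every path of $\cP'$ has exactly two vertices.
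\end{lma}

\begin{proof}
We maintain a path system $\cQ$, a partition $V(\cQ)=Y\cup Z$ and a matching $M$ of arcs from $Z$ to $V(D)\setminus V(\cQ)$. We require that $Z\subseteq\en(\cQ)$ and that all out-neighbours of $Y$ lie in $Y\cup Z$. The current system $\cP'$ is obtained by adding the arcs of $M$ to~$\cQ$. Initially $Y=\emptyset$, $Z=\st(\cP)$ and $\cP'=\cP$.

Suppose that $v(\cP')<2d$ and that some $z\in Z$ is unmatched. Consider the $M$-alternating paths from $z$ in the bipartite graph of arcs from $Z$ to $V(D)\setminus V(\cQ)$. If one of them is augmenting, then augment~$M$. This adds one vertex to $\cP'$, and $z$ is the only end that is lost.

Otherwise, let $Z'\subseteq Z$ and $U\subseteq V(D)\setminus V(\cQ)$ be the sets reached by the alternating paths. Then $M$ matches $Z'\setminus\{z\}$ onto~$U$, and all out-neighbours of $Z'$ lie in $Y\cup Z\cup U$. Move these arcs from $M$ to~$\cQ$, and replace $(Y,Z)$ by $(Y\cup Z',(Z\setminus Z')\cup U)$. The requirements still hold, $\cP'$ is unchanged and $Y$ has grown.

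Hence the process stops. If it stops with $v(\cP')<2d$, then all of $Z$ is matched, so $|Y|+2|Z|<2d$. If $Y\ne\emptyset$, then some vertex of $Y$ has out-degree at most $(|Y|-1)/2+|Z|<d$, since $D$ is oriented. So $Y=\emptyset$, and every path has two vertices.
\end{proof}

An $n$-vertex digraph is a \emph{robust $(\nu,\tau)$-outexpander} if, for every vertex set $X$ with $\tau n<|X|<(1-\tau)n$, at least $|X|+\nu n$ vertices have at least $\nu n$ in-neighbours in~$X$. We use the following two known results.

\begin{thm}[K\"uhn, Osthus and Treglown~\cite{KOT}] \label{thm:KOT}
Let $1/n\ll\nu\le\tau\ll\eta<1$. Every robust $(\nu,\tau)$-outexpander on $n$ vertices with all in-degrees and out-degrees at least $\eta n$ has a Hamiltonian cycle.
\end{thm}

\begin{thm}[Buci\'c~\cite{Bucic}] \label{thm:Bucic}
Every digraph with minimum out-degree at least $18k$ has $k$ vertex-disjoint cycles.
\end{thm}

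\section{Oriented graphs with no long path} \label{sec:main}

In this section we prove Theorem~\ref{thm:main} by studying a longest cycle. We call $(D,C)$ a \emph{$d$-pair} if $D$ is an oriented graph with all out-degrees equal to~$d$, $C$ is a longest cycle of~$D$, $d<|C|<2d$, and $V(C)$ is a $d/4$-trap. A non-empty set $B\subseteq V(C)$ is \emph{$\eps$-closed} if $d^+(b,B^+)\ge(1-\eps)d$ for all $b\in B$.

\begin{lma} \label{lma:exists}
Let $1/d\ll\eps\ll1$. Then every $d$-pair has an $\eps$-closed set.
\end{lma}

\begin{lma} \label{lma:none}
Let $1/d\ll\eps\ll1$. Then no $d$-pair has an $\eps$-closed set.
\end{lma}

Together the lemmas say that $d$-pairs do not exist for large~$d$. We first check that this implies the theorem. The observation about two disjoint long cycles is also used in~\cite{CK}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that every path of $D$ has at most $2d$ vertices. By deleting arcs and passing to a terminal strong component, we may assume that $D$ is strongly connected and that every out-degree is~$d$. Let $C$ be a longest cycle. The end of a longest path has all its out-neighbours on that path, so $|C|>d$. Since $D$ is strongly connected and has at least $2d+1$ vertices, $|C|<2d$.

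Let $P$ be a longest path in $D-V(C)$. Suppose that its end has no out-neighbour on~$C$. Then there is a cycle $C'$ disjoint from $C$ with $|C'|>d$. Using a shortest path from $C'$ to~$C$, we get a path through all vertices of both cycles, which is too long. So the end of $P$ has an out-neighbour on~$C$, and $|P|\le2d-|C|<d$.

By Theorem~\ref{thm:CK}, every non-empty $Y\subseteq V(D)\setminus V(C)$ therefore has a vertex $v$ with $d^+(v,Y)\le3d/4$. Thus $(D,C)$ is a $d$-pair, contradicting Lemmas~\ref{lma:exists} and~\ref{lma:none}.
\end{proof}

The idea for Lemma~\ref{lma:exists} is to cut $C$ at a random set of vertices and to reassemble the pieces in a different order. If there is no closed set, we can arrange that every reassembly uses a detour outside~$C$. The next lemma provides a reassembly that is a single cycle. Ordered blow-ups of alternating cycles were used to reroute Hamiltonian cycles in a similar way in~\cite{BJPS}.

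\begin{lma} \label{lma:perm}
Let $1/n\ll\gamma$, and let $\Gamma$ be a digraph on $\mathbb Z_n$ with $\delta^+(\Gamma)\ge\gamma n$. Then there is a permutation $\sigma\ne\mathrm{id}$ of $\mathbb Z_n$ such that $(i,\sigma(i))$ is an arc whenever $\sigma(i)\ne i$, and the permutation $i\mapsto\sigma(i)+1$ has a single orbit.
\end{lma}

\begin{proof}
Choose $m$ with $m(1-\gamma)^{m-1}\le1/2$. With probability at least $1/2$, a random $m$-set induces a digraph with no sink, and so contains a cycle. A given cycle of length $r$ lies in the random set with probability at most $(m/n)^r$. Hence, for some $2\le r\le m$, at least $cn^r$ tuples in $\mathbb Z_n^r$ trace out a cycle, where $c=1/(2m^{m+1})$.

Let $h=\lceil2r/c\rceil$. Discard the $O(n^{r-1})$ tuples that have two entries at cyclic distance less than~$h$. At least $cn^r/2$ tuples remain. By averaging, there are $x\in\mathbb Z_n^r$ and $0\le t_1<\dots<t_r<h$ such that each $x+(t_j,\dots,t_j)$ is a remaining tuple. Put $u_{i,j}=x_i+t_j$, where $i$ is read modulo~$r$. The $r$ intervals $[u_{i,1},u_{i,r}]$ are disjoint. Let $\sigma(u_{i,j})=u_{i+1,j}$, and let $\sigma$ fix all other points.

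Starting at $u_{i,1}$, the map $\sigma+1$ runs through the intervals
\[
(u_{i+1,1},u_{i+1,2}],\ (u_{i+2,2},u_{i+2,3}],\ \dots,\ (u_{i+r-1,r-1},u_{i+r-1,r}].
\]
It then arrives at $u_{i,r}+1$ and moves along $\mathbb Z_n$ to the next point of the form $u_{i',1}$. So one orbit contains every $u_{i,1}$, and hence every point.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:exists}]
Suppose that the $d$-pair $(D,C)$ has no $\eps$-closed set. Starting with $B=V(C)$, repeatedly remove from $B$ a vertex with more than $\eps d$ out-neighbours outside~$B^+$. This orders $V(C)$. Call $v\in V(C)$ \emph{open} if it has at least $\eps d/2$ out-neighbours outside~$C$. If $v$ is not open, then $vu^+$ is an arc for at least $\eps d/2$ vertices $u$ removed before~$v$.

Apply Lemma~\ref{lma:link} with $X=V(C)$ and $k=d/4$, where $V_0$ is the set of out-neighbours of $V(C)$ outside~$C$. We obtain a set $Z$ with $|Z|\le d^3$. Let $A$ contain each vertex of $C$ independently with probability $p=\eps/10$. By Chernoff's bound, we may fix $A$ such that
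\begin{itemize}
\item $pd/2\le|A|\le3pd$;
\item $d^+(z,A^+)\ge pd/16$ for all $z\in Z$;
\item if $v$ is not open, then $vu^+$ is an arc for at least $p\eps d/4$ vertices $u\in A$ removed before~$v$.
\end{itemize}
Since $|A|\le\eps d/2$, the open vertices of $A$ can be given distinct out-neighbours in~$V_0$. By Lemma~\ref{lma:link}(ii), we obtain disjoint paths $Q_v$, one for each open $v\in A$, such that $Q_v$ runs from $v$ to $Z$ and meets $C$ only in~$v$. For the other $v\in A$, let $Q_v$ be the single vertex~$v$.

Define a digraph $\Gamma$ on $A$ as follows. For distinct $v,u\in A$, include the arc $vu$ if the end of $Q_v$ sends an arc to~$u^+$ and, in addition, $v$ is open or $u$ was removed before~$v$. Then $\delta^+(\Gamma)\ge\eps|A|/12$. Every cycle of $\Gamma$ contains an open vertex, namely its vertex that was removed first.

Identify $A$ with $\mathbb Z_{|A|}$ in the cyclic order of~$C$, and take $\sigma$ from Lemma~\ref{lma:perm}. For each $v$ with $\sigma(v)\ne v$, replace the arc $vv^+$ of $C$ by $Q_v$ followed by the arc to $\sigma(v)^+$. Now the segment of $C$ ending at $v\in A$ is followed by the segment ending at $\sigma(v)+1$. So we obtain a single cycle. It contains $V(C)$ and at least one path $Q_v$ with $v$ open. This contradicts the maximality of~$C$.
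\end{proof}

We next sketch the proof of Lemma~\ref{lma:none}. Cutting $C$ after each vertex of a closed set $B$ gives paths from $B^+$ to~$B$. These cover almost $2d$ vertices, and the arcs from their ends to their starts expand well. So any similar path system can be joined into a cycle. Using Lemma~\ref{lma:wave}, we find a similar system with $2d$ vertices.

\begin{proof}[Proof of Lemma~\ref{lma:none}]
Suppose that $B$ is an $\eps$-closed set in a $d$-pair $(D,C)$. Let
\[
T=B\cap B^+,\qquad S=B^+\setminus B,\qquad R=B\setminus B^+,
\]
and write $t=|T|$ and $s=|S|=|R|$. We have
\begin{align}
(1-\eps)d\le s+t/2<d. \label{eqn:size}
\end{align}
The upper bound holds because $2s+t\le|C|$. For the lower bound, average $d^+(b,B^+)$ over $b\in T$, or take any $b\in B$ if $T=\emptyset$. The following facts are consequences of~\eqref{eqn:size}.
\begin{description}
\item[\rm (a)] At most $2\eps d$ vertices of $C$ lie outside $T\cup S\cup R$. So $v^+\in R$ for all but at most $2\eps d$ vertices $v\in S$.
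\item[\rm (b)] Each $b\in B$ sends arcs to all but at most $t/2+\eps d$ vertices of~$B^+$. As $D$ is oriented, this gives $e(S,R)\le d(t/2+\eps d)$.
\item[\rm (c)] Each $v\in T$ has $d^+(v,T)\ge t/2-\eps d$.
\item[\rm (d)] The number of non-adjacent pairs in~$T$, plus the number of pairs in $T\times S$ that are not arcs, equals $\binom t2+ts-e(T,B^+)\le\eps dt$.
\end{description}
Call a path system $\cP$ \emph{$\beta$-close} if $|\st(\cP)\triangle B^+|\le\beta d$ and $|\en(\cP)\triangle B|\le\beta d$.

\begin{clm} \label{clm:join}
Let $\eps\le\beta\ll\eta\le1/100$. There is no $\beta$-close path system $\cP$ with $v(\cP)=2d$ in which every start has at least $\eta d$ in-neighbours in~$B$.
\end{clm}

\begin{proof}[Proof of claim]
Suppose that $\cP$ is such a system. At least $2d-4\beta d$ vertices of $T\cup S\cup R$ are starts or ends. So $\cP$ has at most $4\beta d$ interior vertices, and at most $4\beta d$ vertices outside~$C$. Call a path of $\cP$ \emph{ordinary} if it is a single arc from $S$ to~$R$. Suppose that $r\in R$ is an end but not a start, and that its path is not ordinary. Then this path has an interior vertex, or starts outside~$B^+$, or starts at a vertex of $T$ that is not an end. Hence all but at most $8\beta d$ vertices of $R$ lie on ordinary paths.

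Call a vertex $v$ \emph{good} if $d^+(v,B^+)\ge d/100$. The vertices of $B$ are good, so at most $\beta d$ ends are not good. We make all ends good in three steps.

Call a vertex \emph{blocked} if it is not good and has fewer than $d/100$ out-neighbours outside~$C$. By~(a), a blocked vertex has at least $0.97d$ out-neighbours in~$R$. If there is a blocked vertex, then $s\ge0.97d$, and so $t/2\le0.03d$. In that case (b) shows that at most $0.04d$ vertices of $S$ are blocked. In the first step, for each blocked end $z$ we choose a different ordinary path $xr$ such that $zr$ is an arc and $x$ is not blocked. We replace the arc $xr$ by~$zr$. Now no end is blocked, and still at most $\beta d$ ends lie outside~$B$.

In the second step, we append a new vertex outside $C$ to each end that is not good. By Lemma~\ref{lma:link}, with $U=V(\cP)\setminus V(C)$, these paths can be prolonged disjointly until each ends at a vertex with at least $d/8$ out-neighbours on~$C$.

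If such a new end $z$ is not good, then $d^+(z,R)\ge d/10$. In the third step, for each such $z$ we choose an unused ordinary path $xr$ for which $zr$ is an arc. We append $r$ to $z$ and discard~$x$. Each vertex discarded here is paid for by a vertex gained in the second step.

The resulting system $\cP'$ is $2\beta$-close and has $v(\cP')\ge2d$. All its ends are good, and $\st(\cP')\subseteq\st(\cP)$. Let $F$ be the digraph on $\cP'$ with an arc from $P$ to $P'\ne P$ whenever the end of $P$ sends an arc to the start of~$P'$. Its order $n$ lies between $0.9d$ and $2.1d$, and all its in-degrees and out-degrees are at least $\eta n/3$. It has no Hamiltonian cycle, because $|C|<2d$.

Choose $\beta\ll\nu\ll\mu\ll\tau\ll\eta$. By Theorem~\ref{thm:KOT}, some set $\mathcal X\subseteq\cP'$ violates the definition of a robust $(\nu,\tau)$-outexpander. Let $\mathcal Y$ be the set of paths with fewer than $\nu n$ in-neighbours in~$\mathcal X$. Then $X=\en(\mathcal X)\cap B$ and $Y=\st(\mathcal Y)\cap B^+$ satisfy
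\[
|X|,|Y|\ge\tau d/2,\qquad |X|+|Y|\ge s+t-3\nu d,\qquad e(X,Y)\le5\nu d^2.
\]
By~(b), $e(X,Y)\ge|X|(|Y|-t/2-\eps d)$. So $|Y|\le t/2+\mu d$, and hence $t\ge\tau d/2$. Let $X'=X\cap T$. Then
\[
|X'|\ge|X|-s\ge t-|Y|-3\nu d\ge t/3.
\]
By~(d), both $|X'||Y\cap S|$ and $\binom{|X'\cap Y|}{2}$ are at most $6\nu d^2$. Thus $|Y\cap S|\le\mu d$ and $|X'\cap Y|\le\mu d$. It follows that $|T\setminus(X'\cup Y)|\le3\mu d$ and $|X'|\le t-|Y|+2\mu d$. Therefore
\[
\frac{e(X',T)}{|X'|}\le\frac{|X'|}2+\frac{e(X,Y)}{|X'|}+3\mu d\le\frac t2-\frac{\tau d}4+5\mu d,
\]
which contradicts~(c).
\end{proof}

Choose $\alpha$ with $\eps\ll\alpha\ll1$. We define constants $\eps\le\lambda\ll\eta$ and a set $H\subseteq B^+$ with $|B^+\setminus H|\le\lambda d$, such that each vertex of $H$ has at least $\eta d$ in-neighbours in~$B$.

\medskip
\noindent\textbf{Case 1: $t\ge\alpha d$.}
Let $H$ be the set of vertices of $B^+$ with at least $t/4$ in-neighbours in~$T$. By~(d), $|S\setminus H|\le2\eps d$. For $v\in T$, let $f(v)$ be $d^+(v,T)-t/2+\eps d$ plus the number of other vertices of $T$ that are not adjacent to~$v$. By (c) and~(d), we have $f\ge0$ and $\sum_{v\in T}f(v)\le3\eps dt$. Also $f(v)\ge t/4$ for $v\in T\setminus H$. So $|T\setminus H|\le12\eps d$, and we take $\lambda=14\eps$ and $\eta=\alpha/4$. In this case $|H|\ge d$ by~\eqref{eqn:size}.

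\medskip
\noindent\textbf{Case 2: $t<\alpha d$.}
Let $H$ be the set of vertices of $B^+$ with at least $|B|/2$ in-neighbours in~$B$. By~(b), we may take $\lambda=2\alpha$ and $\eta=1/100$.

In this case, let $S'$ be the set of vertices of $S$ with fewer than $d/500$ out-neighbours outside~$C$. By (a) and~(b),
\[
0.997d\,|S'|\le e(S',S)+e(S',R)\le|S'|(d-|S'|/2)+\alpha d^2,
\]
and so
\begin{align}
|S'|<d/100. \label{eqn:S'}
\end{align}

In both cases, let $\cP_0$ be the system with start set $H$ in which the path from $v$ is $vv^+$ if $v\in S$ and $v^+\in R$, and is the single vertex $v$ otherwise. By~(a) and~\eqref{eqn:size},
\begin{align}
2d-6\lambda d\le v(\cP_0)<2d,\qquad |B\setminus\en(\cP_0)|\le3\lambda d,\qquad d-|H|\le2\lambda d. \label{eqn:P0}
\end{align}
We extend $\cP_0$ to a system with $2d$ vertices by the following procedure. Apply Lemma~\ref{lma:wave}, and stop if the resulting system $\cP$ has $2d$ vertices. Otherwise $\cP$ consists of $d-j$ disjoint arcs, where $1\le j\le d-|H|$. In particular, we are in Case~2. There are two possibilities.

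Suppose first that some $w\notin\st(\cP)$ has at least $4j$ in-neighbours in $\en(\cP)$. Make $w$ a one-vertex path, deleting the arc of $\cP$ that enters $w$ if there is one. We call $w$ an \emph{extra start of rank~$j$}. The new system extends $\cP$ and has one more path. Repeat the procedure with this system.

Suppose now that there is no such~$w$. Choose $j$ arcs from each end to vertices outside $\st(\cP)$. Viewed as a bipartite graph between tails and heads, these $j(d-j)$ arcs have maximum degree at most~$4j$. By K\H{o}nig's edge-colouring theorem, at least $(d-j)/4$ of them have distinct tails and distinct heads. So at least $d/13$ of them are pairwise vertex-disjoint.

At most $5\alpha d$ starts lie outside~$S$. By~\eqref{eqn:S'}, we can therefore select $2j$ of these disjoint arcs $bw$ such that either $w\notin V(\cP)$, or $xw\in\cP$ for some $x\in S\setminus S'$. Add each selected arc to the system. If $xw\in\cP$, then also replace $xw$ by an arc from $x$ to a new vertex outside~$C$. This is possible because at most $6\lambda d<d/500$ vertices outside $C$ are ever used. Each selected arc gains one vertex and loses one end. So we have an extension of $\cP$ with $2d$ vertices, and we stop.

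Let $\cP_1$ be the final system. Its extra starts have distinct ranks. When an extra start $w$ of rank $j$ was chosen, the system had $2d-2j$ vertices. As $\cP_1$ extends that system, at least $2j$ in-neighbours of $w$ are ends of~$\cP_1$. Consider the extra starts in increasing order of rank, and join each one to the end of another path by an arc. This is possible for $w$, since at most $j-1$ ends have been used before, and only the end of its own path has to be avoided.

We obtain a system $\cP_2$ with $2d$ vertices and start set~$H$. By~\eqref{eqn:P0}, we have $|B\setminus\en(\cP_2)|\le(3+6+2)\lambda d$. Since $|\en(\cP_2)|=|H|\le|B|$, the system $\cP_2$ is $22\lambda$-close. This contradicts Claim~\ref{clm:join}.
\end{proof}

\section{Digraphs with no short cycles} \label{sec:girth}

In this section we prove Theorem~\ref{thm:girth}. A longest cycle need no longer be a trap, so we first have to find a small trap by other means.

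\begin{lma} \label{lma:trap}
For all $K\ge1$ and $0<\eps<1$, there exist $0<\gamma\le\eps$ and $N\ge1$ such that the following holds for large~$d$. If $\delta^+(D)\ge d$ and every path of $D$ has at most $Kd$ vertices, then some induced subdigraph $D'$ with $\delta^+(D')\ge(1-\eps)d$ has a $\gamma d$-trap of size at most~$Nd$.
\end{lma}

The second lemma replaces a small proportion of a trapping cycle by paths whose total length is proportional to the girth.

\begin{lma} \label{lma:improve}
Let $1/d\ll\theta\ll\gamma,1/g$. Let $D$ be a digraph of girth at least $g$ whose out-degrees lie between $0.99d$ and~$d$. Let $C$ be a cycle such that $|C|\le gd$ and $V(C)$ is a $\gamma d$-trap, and let $X\subseteq V(C)$ with $|X|\ge\gamma d$. Then there is a cycle $C'$ with
\[
|C'|\ge(1-\theta)|C|+\theta gd/41\qquad\text{and}\qquad|V(C')\cap X|\ge(1-2\theta)|X|.
\]
\end{lma}

We deduce the theorem before proving the lemmas.

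\begin{proof}[Proof of Theorem~\ref{thm:girth}]
There is always a path of length~$d$, so let $g>50$. We may assume that every out-degree is~$d$. Suppose that every path has at most $Kd$ vertices, where $K=g/49$. Apply Lemma~\ref{lma:trap} with $\eps=1/200$ to obtain $\gamma$, $N$, $D'$ and a $\gamma d$-trap $X'$ of~$D'$. Set
\[
\gamma_0=\frac{\gamma^2}{64N},\qquad\gamma_1=e^{-100K}\gamma_0,\qquad\gamma_2=\frac{\gamma\gamma_1}{2N}.
\]
Starting with~$D'$, we repeat the following step. Suppose that some set of at least $\gamma_1d$ surviving vertices of $X'$ is not a $\gamma_2d$-trap of the current digraph. Then pass to the subdigraph induced by a set $Y$ witnessing this. There are at most $N/\gamma_1$ steps, so each surviving vertex loses at most $\gamma d/2$ out-neighbours in total.

Let $D''$ be the final digraph and let $X=X'\cap V(D'')$. Then $\delta^+(D'')\ge0.99d$, and $X$ is a $\gamma d/2$-trap of~$D''$. Moreover, every set containing at least $\gamma_1d$ vertices of $X$ is a $\gamma_2d$-trap. From now on we work in~$D''$.

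We show that some cycle contains at least $\gamma_0d$ vertices of~$X$. Apply Lemma~\ref{lma:link} to $X$ and the set of its out-neighbours outside~$X$, obtaining~$Z$. Choose each vertex of $X$ with probability $\gamma/(8N)$. By Chernoff's bound, we get a set $A\subseteq X$ with $|A|\le\gamma d/4$ such that every $v\in X\cup Z$ with $d^+(v,X)\ge\gamma d/4$ has $d^+(v,A)\ge\gamma_0d$. The vertices $v\in A$ with $d^+(v,X)<\gamma d/4$ can be given distinct out-neighbours outside~$X$, which we link to~$Z$. This gives a path system with start set $A$ in which every end has at least $\gamma_0d$ out-neighbours in~$A$. Concatenate these paths for as long as possible. The final end then closes a cycle through at least $\gamma_0d$ of them.

Among the cycles meeting~$X$, choose $C$ to maximise
\[
\Phi(C)=|C|+\frac d{100}\ln|V(C)\cap X|.
\]
Since $|C|\le Kd$, we have $|V(C)\cap X|\ge\gamma_1d$. So $V(C)$ is a $\gamma_2d$-trap. Lemma~\ref{lma:improve}, applied with $\gamma_2$ and $V(C)\cap X$, gives a cycle $C'$ with
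\[
\Phi(C')-\Phi(C)\ge\theta d\left(\frac g{41}-\frac g{49}-\frac3{100}\right)>0,
\]
a contradiction.
\end{proof}

To prove Lemma~\ref{lma:trap}, we grow a path until we reach a vertex that sends arcs back to many different parts of it. If there is no small trap, then the path can be continued in many disjoint ways at each stage. We obtain a long path by repeatedly jumping back and following a fresh continuation.

\begin{proof}[Proof of Lemma~\ref{lma:trap}]
Choose an integer $m$ such that $h=\lfloor\eps m/4\rfloor$ satisfies $\binom h2>2Km$. Let $q=\lfloor d/m\rfloor$, $J=2Km$, $\gamma=\eps/(4J)$ and $N=2^{J+1}K$. Suppose that the conclusion fails.

A \emph{stage of depth $j$} consists of a path $W$ with last vertex~$v$, disjoint $q$-vertex subpaths $P_1,\dots,P_j$ of $W-v$, and a set $R$ with $R\cap V(W)=\{v\}$. We require that each vertex of $R$ has at most $j\gamma d$ out-neighbours outside $R\cup V(P_1)\cup\dots\cup V(P_j)$. Since $|W|\le Kd$, every stage has depth at most~$J$. A vertex \emph{sees} a set $I\subseteq[j]$ if it has an out-neighbour on $P_i$ for every $i\in I$.

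\begin{clm} \label{clm:climb}
For every stage of depth~$j$, there are an integer $a\ge0$, a set $I\subseteq[j]$ with $|I|=h-a$, and paths $Q,Q'$ in $D[R]$ with the following properties. The path $Q$ starts at~$v$, the ends of both paths see~$I$, and
\[
|Q|\ge aq,\qquad|Q'|\ge\binom a2q.
\]
\end{clm}

\begin{proof}[Proof of claim]
We use downward induction on~$j$. If some vertex reachable from $v$ in $D[R]$ sees a set of size~$h$, then take $a=0$. Otherwise, every such vertex has at most $hq+j\gamma d\le\eps d/2$ out-neighbours outside~$R$. Choose a $q$-vertex path $P_{j+1}$ in $D[R]$ that starts at~$v$. Let $R'$ be the set of vertices that are reachable in $D[R]-V(P_{j+1})$ from an out-neighbour of the end of $P_{j+1}$. Then $R'\ne\emptyset$ and $\delta^+(D[R'])\ge d-\eps d/2-q\ge(1-\eps)d$.

Let $X\subseteq R'$ be any set with $|X|\le Nd$. By assumption it is not a $\gamma d$-trap of $D[R']$. So there is a non-empty $Y\subseteq R'\setminus X$ in which each vertex has fewer than $\gamma d$ out-neighbours in $R'\setminus Y$. Prolong $W$ by $P_{j+1}$, and then by a path $L$ in $D[R']$ that meets $Y$ exactly in its last vertex. Together with~$Y$, this is a stage of depth $j+1$. The induction hypothesis gives a subset of $[j+1]$ and two paths $Q,Q'$ in $D[Y]$.

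Do this $2^{j+1}+1$ times, where each time $X$ is the union of the paths $LQ$ found so far. Two rounds give the same set~$I$, and hence the same~$a$. Let $L_1Q_1$ come from the earlier of these rounds, and $Q_2'$ from the later one. These two paths are disjoint. Put $Q=P_{j+1}L_1Q_1$, so that $|Q|\ge(a+1)q$.

If $j+1\notin I$, then $a$, $I$, $Q$ and $Q_2'$ are as required. If $j+1\in I$, then the end of $Q_2'$ has an out-neighbour $w$ on~$P_{j+1}$. Let $Q'$ be $Q_2'$ followed by the part of $Q$ from $w$ onwards. Then $|Q'|\ge\binom a2q+aq=\binom{a+1}2q$. So $a+1$, $I\setminus\{j+1\}$, $Q$ and $Q'$ are as required.
\end{proof}

A single vertex, together with $R=V(D)$, is a stage of depth~$0$. For this stage $I=\emptyset$ and $a=h$. Thus $|Q'|\ge\binom h2q>Kd$, a contradiction.
\end{proof}

For Lemma~\ref{lma:improve} we need the degree form of the regularity lemma for digraphs~\cite{AS}, with a prescribed initial partition. An ordered pair $(U,U')$ of disjoint sets has \emph{density} $e(U,U')/(|U||U'|)$. It is \emph{$\eps$-regular} if the density changes by less than $\eps$ whenever we pass to subsets of relative size at least~$\eps$.

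\begin{lma} \label{lma:reg}
For all $\eps>0$ and $m$ there exists $M$ such that the following holds for all $\rho\in[0,1]$ and large~$n$. Let $\Gamma$ be an $n$-vertex digraph whose vertices are partitioned into at most $m$ classes. Then there are between $1/\eps$ and $M$ disjoint \emph{clusters} of equal size, each inside one class, which cover all but at most $\eps n$ vertices. Moreover, we can delete at most $(\rho+\eps)n$ out-arcs at each vertex so that no cluster spans an arc, and each ordered pair of clusters is $\eps$-regular with density $0$ or at least~$\rho$.
\end{lma}

\begin{proof}[Proof of Lemma~\ref{lma:improve}]
Choose $\theta\ll1/L\ll1/M\ll\eps\ll\rho\ll\gamma,1/g$, where $L$ is an integer and $M$ is as in Lemma~\ref{lma:reg} with $m=g+1$. Let $V_0$ be the set of vertices outside $C$ at distance at most $L$ from~$C$. Apply Lemma~\ref{lma:link} to $V(C)$ and $V_0$, obtaining~$Z$. The size of $V_0\cup Z$ is polynomial in~$d$.

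Split $C$ into subpaths with between $\sqrt d$ and $2\sqrt d$ vertices, which we call \emph{windows}. Select each window independently with probability~$\theta$, and let $A$ be the set of vertices in selected windows. By Hoeffding's inequality, we may fix $A$ so that
\begin{align}
\big||A\cap U|-\theta|U|\big|\le d^{0.9} \label{eqn:sample}
\end{align}
whenever $U$ is $V(C)$, or $X$, or the out-neighbourhood in $V(C)$ of a vertex of $V(C)\cup V_0\cup Z$. In particular, $\gamma\theta d/2\le|A|\le2g\theta d$.

For each $a\in A$ in turn, grow a path $P_a$ from $a$ through unused vertices outside~$C$. If it reaches $L$ vertices, then stop and call $a$ \emph{long}. If it gets stuck before this, call $a$ \emph{short}. These paths use at most $L|A|\le\min\{\gamma d/2,d/100\}$ vertices. So if $a$ is short, then the end of $P_a$ has at least $0.98d$ out-neighbours on~$C$. By Lemma~\ref{lma:link}, we may prolong the paths of the long vertices so that they end in $Z$ and all the paths remain disjoint.

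Let $\Gamma$ be the digraph on $A$ with an arc from $a$ to $a'\ne a$ if the end of $P_a$ sends an arc to~$a'$. By~\eqref{eqn:sample}, short vertices have out-degree at least $0.97\theta d$ in~$\Gamma$, and long vertices have out-degree at least $\gamma\theta d/3$. Give $a$ the \emph{weight} $\min\{|P_a|,g\}$. Each cycle of $\Gamma$ expands to a cycle of~$D$, so it has total weight at least~$g$.

Apply Lemma~\ref{lma:reg} to~$\Gamma$. Here the long vertices form one class, and the short vertices are classified by weight. Let $n_1$ be the size of a cluster. Let $\cR$ be the digraph on the clusters whose arcs are the pairs of positive density. Every cluster has an out-neighbour in~$\cR$, and clusters of short vertices have out-degree at least $0.96\theta d/n_1$. Let $\cR_0$ be a terminal strong component of~$\cR$. We use three standard properties of regular pairs.
\begin{description}
\item[\rm (a)] If $U_1\dots U_r$ is a walk in $\cR$ with $r\le2M$, and $U_i'\subseteq U_i$ has size at least $\sqrt\eps n_1$ for each~$i$, then $\Gamma$ has a path $u_1\dots u_r$ with $u_i\in U_i'$.
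\item[\rm (b)] Given a cycle of $\cR$ and a subset of size at least $0.98n_1$ in each of its clusters, there is a path of $\Gamma$ within these subsets that uses at least $0.97n_1$ vertices of each.
\item[\rm (c)] For each cycle of $\cR$, some cycle of $\Gamma$ goes around it exactly twice.
\end{description}
For (a) and~(b), choose the vertices greedily, so that each sends arcs to at least a $\rho/2$ proportion of the unused part of the next set. At each step this excludes at most $\eps n_1$ candidates. For~(c), take a vertex with at least $\rho n_1/2$ out-neighbours in the next cluster and as many in-neighbours in the previous one, and apply~(a).

For each cluster $U$ of~$\cR_0$, fix an out-neighbour and an in-neighbour of $U$ in~$\cR_0$. Call $u\in U$ \emph{typical} if it has at least $\rho n_1/2$ out-neighbours in the former and as many in-neighbours in the latter. All but at most $2\eps n_1$ vertices of $U$ are typical. Reserve each typical vertex with probability $1/100$. We may assume that each cluster of $\cR_0$ has between $0.005n_1$ and $0.015n_1$ reserved vertices, and that each typical vertex has at least $\rho n_1/300$ reserved vertices in each of these two neighbourhoods. By~(a), any typical vertex can be joined to any other by a path of $\Gamma$ whose interior consists of at most $M+1$ reserved vertices. This remains true if the interior must avoid a given set of $O(\sqrt d)$ vertices.

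In each selected window with at least two typical vertices, delete the part of $C$ between the first typical vertex $x_i$ and the last typical vertex~$y_i$. Let $F$ be the set of typical vertices that remain on~$C$. Then $|F|=O(\sqrt d)$. In particular, there is at least one pair $(x_i,y_i)$.

Next we choose disjoint cycles of~$\cR_0$. To each of them we apply~(b), using the typical vertices that are neither reserved nor in~$F$. This gives at most $M$ disjoint paths of~$\Gamma$. Let $W$ be their vertex set. We claim that the cycles can be chosen so that
\begin{align}
\sum_{a\in W}|P_a|\ge\theta gd/40. \label{eqn:gain}
\end{align}
If $\cR_0$ has a cluster of long vertices, take one cycle through it. Then the sum is at least $Ln_1/2$, which suffices because $n_1\ge\gamma\theta d/(4M)$. Otherwise, Theorem~\ref{thm:Bucic} gives at least $\theta d/(19n_1)$ disjoint cycles in~$\cR_0$. By~(c), the weights of the clusters on each of them add up to at least $g/2$. So the sum is at least $0.97\theta gd/38$, and \eqref{eqn:gain} holds.

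Using reserved vertices outside~$F$, join each $x_i$ to $y_i$ by disjoint paths of~$\Gamma$, where the path from $x_1$ to $y_1$ passes through all the paths that make up~$W$. Replace each vertex $a$ on these paths, other than the~$y_i$, by~$P_a$. Together with what remains of~$C$, this forms a cycle $C'$ of~$D$. It contains $V(C)\setminus A$ and every $P_a$ with $a\in W$. The lemma now follows from \eqref{eqn:sample} and~\eqref{eqn:gain}.
\end{proof}

\section{Edge-coloured graphs} \label{sec:col}

Finally we prove the two corollaries. We write $c(uv)$ for the colour of an edge~$uv$.

\begin{proof}[Proof of Corollary~\ref{cor:deg}]
Let $f$ be a vertex colouring with $c(uv)\in\{f(u),f(v)\}$ for every edge~$uv$. Draw an arc from $u$ to $v$ whenever $c(uv)\ne f(u)$. This gives an oriented graph with minimum out-degree at least $\delta^c(G)-1$. Arcs entering $v$ have colour~$f(v)$, and arcs leaving $v$ do not. So directed paths are p.c., and Theorem~\ref{thm:main} applies.
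\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:girth}]
For each vertex $v$ and each colour at~$v$, label that colour \emph{in} or \emph{out} at $v$, uniformly and independently. Draw an arc from $u$ to $v$ if $c(uv)$ is out at $u$ and in at~$v$. We get an oriented graph whose paths and cycles are all p.c.

Fix a vertex $u$ and $d$ edges of distinct colours at~$u$. These become out-arcs of $u$ independently, each with probability $1/4$. By Chernoff's bound, $u$ has out-degree less than $d/8$ with probability at most $e^{-d/32}<1/n$. So some labelling gives minimum out-degree at least $d/8$, and Theorem~\ref{thm:girth} applies.
\end{proof}

For sharpness, colour each arc of an oriented graph by its head. A regular tournament on $2d-1$ vertices then has minimum colour degree~$d$, so Corollary~\ref{cor:deg} is best possible. In such a colouring, every p.c.\ cycle is directed and every p.c.\ path is a union of at most two directed paths. Hence Example~\ref{exm:lift} has no p.c.\ cycle of length less than $2r$ and no p.c.\ path of length $2r(d+2)$. Its order is polynomial in~$d$, so the path length in Corollary~\ref{cor:girth} is optimal up to the constant.

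\end{document}
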